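\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{LM}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\EP}{EP}

\title{\textbf{On the Franke filtration of a $p$-adic symmetric space}}
\author{Claude}
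\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the fixed group of an involution of a reductive $p$-adic group $G$, and let $\chi$ be any character of $H$. The $(H,\chi)$-periods of all finite length representations of $G$ give a space $\A(X)$ of functions on $X=H\backslash G$. We filter $\A(X)$ by rate of growth, and prove that the graded pieces are exactly the full representations induced, in Langlands position, from tempered functions on symmetric spaces of Levi subgroups. This is the analogue of Franke's theorem on automorphic forms. In particular every period comes from tempered periods by analytic continuation and differentiation. For trivial $\chi$ we deduce that the Plancherel decomposition of $L^2(X)$ induces a filtration of $C_c^\infty(X)$ whose graded pieces are determined, at every infinitesimal character, by the relative discrete series and the unitary scattering operators. The proof rests on a conservation law for the growth of periods in holomorphic families.
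\end{abstract}

\section{Introduction}

The starting point of this paper is Matringe's computation of the local Bump--Friedberg $L$-factor \cite{M}. It combines deformation in families with a classification, in terms of discrete series, of the generic representations of $GL(n,F)$ that have a linear period, twisted by a character with real part in $[-1/2,1/2]$. Similar classifications of generic representations or standard modules have since been found for other pairs (see \cite{ALMSY,MOY2}). Behind them lies a general question: how are all the periods of all representations built from the square-integrable ones? For automorphic forms, the corresponding question is answered by Franke's filtration \cite{Fr}. We prove its analogue for every $p$-adic symmetric space. The representations need not be generic, unitary or irreducible, and the space need not be tempered.\\

Section \ref{prelim} fixes notation and recalls the Bernstein centre, the geometric lemma and constant terms. Let $\A(X)$ be the space of $\chi$-equivariant functions on the symmetric space $X$ that generate a representation of finite length. In Section \ref{growth} we attach to $f\in\A(X)$ its rate of growth $\gamma(f)\geq0$, which vanishes exactly when $f$ is tempered.\\

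Section \ref{deformation} contains the main new tool (Theorem \ref{conservation}). If $f_s\in\A(X)$ is a holomorphic family with infinitesimal character $z_s$, then
$$\|z_s\|^2-\gamma(f_s)^2$$
is independent of $s$, outside a countable set. Here $\|z\|$ is the norm of the real part of $z$. So the growth of a family far from the origin, which is easy to compute, controls its growth everywhere.\\

In Section \ref{filtration} we prove the main result (Theorem \ref{main}). For every character $\chi$, unitary or not, and every $r\geq0$,
$$\A(X)_{\leq r}/\A(X)_{<r}\ \simeq\bigoplus_{\lambda\in\Lambda,\ |\lambda|=r} I_{P_\lambda}\big(\T(X_{P_\lambda})_{-\lambda}\big).$$
Here $\Lambda$ is the closed positive chamber of $X$, and $\T(X_{P_\lambda})$ is the space of tempered functions on the symmetric space of the Levi subgroup centralising $\lambda$. That the left side injects into the right is a routine form of Langlands' lemma. The content of the theorem is surjectivity: every leading term is attained without increasing the growth, even at poles of the Eisenstein integrals and at points of reducibility.\\

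In Section \ref{plancherel} we take $\chi=1$ and combine this with the description of the Harish-Chandra Schwartz space by Delorme, Harinck and Sakellaridis \cite{DHS}. Ordering the series in $L^2(X)$ by the norm of their infinitesimal characters filters $C_c^\infty(X)$. Theorem \ref{algebraic} shows that this filtration is dual to the filtration by growth, and expresses its graded pieces through relative discrete series. As a consequence, the Plancherel decomposition determines the Euler--Poincar\'e multiplicity of every irreducible representation. Section \ref{standard} returns to the problem of \cite{M} and classifies distinguished modules induced from discrete series, for all tempered pairs.\\

The closest earlier results are the following. Constant terms are due to Lagier, Kato--Takano and Delorme \cite{La,KT,D1}. Meromorphic families of periods were constructed in \cite{BD,MOY1,CM}, and Carmona and Delorme \cite{CD} computed the constant terms of those attached to open orbits. Generic distinction in families is studied in \cite{CC}, and completeness of intertwining periods for unimodular tempered pairs in \cite{LM}. The Plancherel formula is in \cite{SV,D2}. The paper \cite{DHS} also describes $C_c^\infty(X)$ by relatively cuspidal data, through a fractional ideal that is left unidentified; our description of the graded pieces involves no such unknown. The use of a Laurent coefficient to split off a leading term is Franke's idea.

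We do not classify the relative discrete series, nor compute the extensions between the graded pieces. So we do not obtain a criterion for the distinction of an arbitrary irreducible representation. For nontrivial $\chi$, our general reduction stops at tempered functions.

\section{Preliminaries}\label{prelim}

\subsection{Notation and basic facts}

Let $F$ be a $p$-adic field, $\mathbf G$ a connected reductive $F$-group, $G=\mathbf G(F)$, and $\theta$ an $F$-involution of $\mathbf G$. Representations are smooth and complex. Parabolic induction $I_P$ and the Jacquet functor $r_P$ are normalised, while $\Ind$ and $\ind$ are not.

Let $\mathbf X=\mathbf G^\theta\backslash\mathbf G$, with base point $x_0$. For $x=x_0g\in\mathbf X(F)$, the element $g^{-1}\theta(g)$ lies in $G$, and the stabiliser $G_x$ is the fixed group of $\theta_x=\mathrm{Int}(g^{-1}\theta(g))\circ\theta$. For a subgroup $J$ of $G$ we put $J_x=J\cap G_x$.

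\begin{df}
A \emph{symmetric $G$-space} is a union $X$ of $G$-orbits in $\mathbf X(F)$, with characters $\chi_x$ of the groups $G_x$ that are compatible with conjugation. We set
$$C^\infty(X)=\bigoplus_{x\in X/G}\Ind_{G_x}^G\chi_x,\qquad \Sc(X)=\bigoplus_{x\in X/G}\ind_{G_x}^G\chi_x^{-1}.$$
The sums are finite and $C^\infty(X)=\Sc(X)^\vee$. The space $\A(X)$ of \emph{admissible functions} consists of the elements of $C^\infty(X)$ that generate a representation of finite length.
\end{df}

We have $\Hom_G(\pi,C^\infty(X))=\bigoplus_x\Hom_{G_x}(\pi,\chi_x)$, and we call $\pi$ \emph{distinguished} if this space is nonzero.

Fix a $\theta$-stable maximal split torus $A_0$ containing a maximal $\theta$-split torus, with Weyl group $W$. Levi and parabolic subgroups contain $A_0$, except in the proof of Lemma \ref{split}. The opposite of $P$ is $\bar P$. Give $\fa=X^*(A_0)\otimes\R$ an inner product invariant under $W$ and $\theta$. If $\theta_x$ stabilises $A_0$, it acts on $\fa$ through $W\theta$, hence isometrically. Let $\fa^-$ be the $(-1)$-eigenspace of $\theta$, and $v^-$ the projection of $v\in\fa$ on it.

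For a Levi subgroup $M$, put $\fa_M=X^*(M)\otimes\R\subset\fa$ and $\fa_M^-=\fa_M\cap\fa^-$. For $\nu=\sum s_i\xi_i\in\fa_M\otimes\C$ with $\xi_i\in X^*(M)$, write $m^\nu=\prod|\xi_i(m)|^{s_i}$, and let $V_\nu$ be the twist of a representation $V$ of $M$ by this character.

Choose the positive roots so that some element $u_0$ in general position in $\fa^-$ is dominant. For dominant $b\in\fa$, let $P_b$ be the standard parabolic subgroup whose Levi factor has the roots orthogonal to $b$. Let $\Lambda$ be the cone of dominant elements of $\fa^-$. A standard parabolic subgroup $P=MN$ is \emph{split} if $P=P_u$ for some $u\in\Lambda$. For standard $P$ we set
$$X_P=\{x\in X:\ \theta_x(P)=\bar P\}.$$

\begin{LM}\label{split}
If $X_P$ is nonempty, then $P$ is split, and $\theta_x=\theta$ on $\fa_M$ for every $x\in X_P$. For split $P$, the set $X_P$ with the characters $\chi_x|_{M_x}$ is a symmetric $M$-space.
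\end{LM}
\begin{proof}
If $X_P\neq\emptyset$, the points $y\in\mathbf X$ such that $\theta_y(\mathbf P)$ is opposite to $\mathbf P$ form the open $\mathbf P$-orbit. This orbit meets the Zariski dense set $x_0G$, so some conjugate of $P$ is opposite to its image under $\theta$. The minimal parabolic subgroups with this property are conjugate under $G$, and $P_{u_0}$ is one of them \cite[\S4]{HW}. Hence $P\supset P_{u_0}$, so $x_0$ lies in the open $\mathbf P$-orbit and $\theta(P)=\bar P$. The sum $u$ of the roots in $N$ then lies in $\Lambda$, and $P=P_u$. Finally, for split $P$ and $p\in\mathbf P$ we have $\theta_{x_0p}(\mathbf P)=p^{-1}\bar{\mathbf P}p$. So $X_P=X\cap x_0\mathbf M$, which gives the remaining assertions.
\end{proof}

All that we do for $X$ applies to $X_P$. The split parabolic subgroups of $M$ are the $Q\cap M$ with $Q\subset P$ split, and $(X_P)_{Q\cap M}=X_Q$.

\subsection{Infinitesimal characters}

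Let $\Omega(G)$ be the variety of classes $z=[L,\rho]$ of cuspidal pairs, and $\fz(G)$ its ring of regular functions, the Bernstein centre \cite{Be1}. Its action is compatible with $I_P$ and $r_P$ through the finite map $\Omega(M)\to\Omega(G)$. A vector generates a representation of finite length if and only if it is $\fz(G)$-finite. A representation $V$ consisting of such vectors is the direct sum of its generalised eigenspaces $V[z]$, called its \emph{components}.

Let $\re\rho\in\fa_L$ be the real part of the central character of $\rho$, and put $\|[L,\rho]\|=|\re\rho|$. For $y=[L,\rho]\in\Omega(M)$, let $e(y)$ be the orthogonal projection of $\re\rho$ on $\fa_M$.

A \emph{line} in $\Omega(G)$ is a map $s\mapsto z_s=[L,\rho_{sb}]$ defined on $\C$, where $b\in\fa_L$. We call $b$ its \emph{direction}. Its \emph{lifts} to $\Omega(M)$ are the finitely many lines $[wL,(w\rho)_{swb}]$ with $w\in W$ and $wL\subset M$. Their values at $s$ make up the fibre above $z_s$. A statement holds for \emph{generic} $s$ if it holds outside a countable set. Distinct lifts take distinct values for generic $s$.

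\begin{LM}\label{jacquet}
Let $z_s=[L,\rho_{sb}]$ with $b$ dominant. Let $P_b=MN$ and $y_s=[L,\rho_{sb}]\in\Omega(M)$. For generic $s$, every nonzero finite length representation $V=V[z_s]$ satisfies $(r_{P_b}V)[y_s]\neq0$.
\end{LM}
\begin{proof}
We may take $V$ irreducible, so $V\subset I_R(\rho_{sb})$ for some $R$ with Levi factor $L$. Put $R'=(R\cap M)N$. A minimal gallery from $R$ to $R'$ crosses only roots not orthogonal to $b$. For generic $s$, the corresponding corank one representations induced from $\rho_{sb}$ are irreducible, and do not depend on the choice between the two parabolic subgroups \cite[VI.8]{R}. So $I_R(\rho_{sb})\simeq I_{R'}(\rho_{sb})$, and Frobenius reciprocity concludes.
\end{proof}

We use Bernstein's second adjointness theorem in the following form (\cite{Be2}, \cite[VI.9]{R}). The open Bruhat cell gives an injection $\iota:V\to r_PI_{\bar P}V$, which is the unit of an adjunction
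$$\Hom_G(I_{\bar P}V,V')\simeq\Hom_M(V,r_PV').$$
Comparison with Frobenius reciprocity gives $r_P(\Pi^\vee)\simeq(r_{\bar P}\Pi)^\vee$ for every smooth representation $\Pi$, compatibly with restriction in stages. This pairing is computed by canonical lifts. In particular, given a compact open subgroup $K$ and $\Psi\in r_{\bar P}\Pi$, there is $\Phi\in\Pi$ such that
\begin{equation}\label{lift}
\la\bar f,\Psi\ra=\la f,\Phi\ra\quad\text{for all }f\in(\Pi^\vee)^K,
\end{equation}
where $\bar f$ is the image of $f$ in $r_P(\Pi^\vee)$.

\subsection{Parabolic orbits and constant terms}

We recall the geometric lemma for symmetric spaces (\cite[Theorem 5.2]{BZ}, \cite{HW}, \cite[\S\S3--4]{O}).

\begin{prop}\label{geometric}
Let $R=MU$ be a parabolic subgroup. It has finitely many orbits in $X$, and each contains a point $x$ with $\theta_x(A_0)=A_0$. For such $x$ put
$$L=M\cap\theta_x(M),\qquad Q=M\cap\theta_x(R),\qquad \delta_x=(\delta_{R_x}\delta_{QU}^{-1/2})|_{L_x}.$$
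Then $(r_R\Sc(X))^\vee$ has a finite filtration, indexed by the orbits, with graded pieces
$$D_x=I_Q^M\big(\Ind_{L_x}^L\delta_x\chi_x\big).$$
The orbits with $\theta_x(R)=\bar R$ are open and have $\delta_x=1$, and the sum of their pieces is a quotient.
\end{prop}

For split $P$, taking $R=\bar P$ gives a surjection
$$r_PC^\infty(X)\simeq(r_{\bar P}\Sc(X))^\vee\longrightarrow C^\infty(X_P).$$
The image $f_P$ of $f\in C^\infty(X)$ is its \emph{constant term}. It is admissible if $f$ is. With compatible measures, $(f_P)_{Q\cap M}=f_Q$ for split $Q\subset P$.

\begin{rem}\label{asymptotic}
This is the constant term of \cite{La,KT,D1}. Indeed, let $x\in X_P$, and let $K$ be a small subgroup with an Iwahori factorisation such that $xK=x(K\cap\bar P)$. If $a$ is central in $M$ and contracts $N$ enough, the $K$-fixed vectors supported on $xaK$ are canonical lifts. Hence $f(xa)=\delta_P^{1/2}(a)f_P(xa)$ for $K$-fixed $f$.
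\end{rem}

Let $b$ be dominant and $P=P_b=MN$. If $b\in\Lambda$, let $\K_b$ be the kernel of $r_PC^\infty(X)\to C^\infty(X_P)$. Otherwise put $\K_b=r_PC^\infty(X)$. By Lemma \ref{split}, in both cases $\K_b$ is filtered by the pieces $D_x$ with $\theta_xb\neq-b$. The next lemma is a form of the central character argument of Blanc and Delorme \cite{BD}.

\begin{LM}\label{kill}
For every line $y_s$ in $\Omega(M)$ with direction $b$, there is $\zeta\in\fz(M)$ that annihilates $\K_b$ and satisfies $\zeta(y_s)\neq0$ for generic $s$.
\end{LM}
\begin{proof}
It suffices to treat one piece $D_x$ and to take a product. As $b+\theta_xb$ is a nonzero element of $\fa_L$, there is a central element $a$ of $L$, fixed by $\theta_x$, with $a^b\neq1$. It acts on $\Ind_{L_x}^L\delta_x\chi_x$ by a scalar $\kappa$. Writing $\omega$ for central characters and $W_M$ for the Weyl group of $M$, define
$$\zeta([L',\rho])=\prod_{w\in W_M,\ wL'\subset L}(\omega_{w\rho}(a)-\kappa).$$
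This is a regular function on $\Omega(M)$. Its pullback to $\Omega(L)$ is divisible by $a-\kappa$, so it annihilates $D_x$. Along $y_s$, each factor is a nonconstant function $\omega_{w\rho}(a)a^{sb}-\kappa$, because $W_M$ fixes $b$.
\end{proof}

\section{Growth and leading terms}\label{growth}

For split $P=MN$ put $\Lambda_P=\Lambda\cap\fa_M$, and let $p_P(v)$ be the point of this polyhedral cone nearest to $v\in\fa$. The map $p_P$ is Lipschitz, positively homogeneous and piecewise linear, and it factors through the projection on $\fa_M^-$. We have $\la v,u\ra\leq\la p_P(v),u\ra$ for $u\in\Lambda_P$, and $|p_P(v)|<|v|$ unless $v\in\Lambda_P$.

\begin{df}
Let $f\in\A(X)$. The \emph{exponents} of $f$ along a split $P=MN$ are the vectors $e(y)$, for those $y\in\Omega(M)$ such that $(gf)_P$ has a nonzero $y$-component for some $g\in G$. The \emph{growth} of $f\neq0$ is
$$\gamma(f)=\max|p_P(-e)|,$$
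taken over all split $P$, including $G$, and all exponents $e$ of $f$ along $P$. The conditions $\gamma(f)\leq r$ and $\gamma(f)<r$, which we regard as satisfied by $f=0$, define subrepresentations $\A(X)_{\leq r}$ and $\A(X)_{<r}$. The elements of $\T(X)=\A(X)_{\leq0}$ are called \emph{tempered}.
\end{df}

So $f$ is tempered if and only if its exponents along each $P$ are nonnegative on $\Lambda_P$, which is Casselman's condition. On each $\A(X)[z]$ the growth takes finitely many values.

Let $\lambda\in\Lambda$ and $P=P_\lambda=MN$. The character $m^\lambda$ is trivial on $M_x$ for $x\in X_P$. So there is a positive function $\beta_\lambda$ on $X_P$ with $\beta_\lambda(xm)=\beta_\lambda(x)m^\lambda$. Multiplication by $\beta_\lambda^s$ twists the action of $M$ by $s\lambda$ and preserves supports. Hence it adds $\re(s)\lambda$ to all exponents. We put
$$\T_\lambda=\beta_\lambda^{-1}\T(X_P)\simeq\T(X_P)_{-\lambda}.$$

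\begin{LM}\label{cone}
Let $Q$ be split with Levi factor $L$, and $e\in\fa_L$. If $p_Q(-e)=\lambda$, then $Q\subset P$ and the projection of $e$ on $\fa_M^-$ is $-\lambda$. A function $\varphi\in\A(X_P)$ lies in $\T_\lambda$ if and only if $p_Q(-e)=\lambda$ for all split $Q\subset P$ and all exponents $e$ of $\varphi$ along $Q\cap M$.
\end{LM}
\begin{proof}
The conditions $\lambda\in\Lambda_Q$ and $Q\subset P$ are equivalent. When they hold, $p_Q(-e)=\lambda$ means that $\la e+\lambda,u-\lambda\ra\geq0$ for all $u\in\Lambda_Q$. The vectors $u-\lambda$ generate the cone of elements of $\fa_L^-$ that are dominant for $M$. This is the cone attached to $Q\cap M$ in $M$, and it contains the subspace $\fa_M^-$.
\end{proof}

For $f\in\A(X)$, define its \emph{leading term} $\ell_\lambda(f)\in I_P(\A(X_P))$ by letting $\ell_\lambda(f)(g)$ be the sum of the $y$-components of $(gf)_P$ with $e(y)^-=-\lambda$. The map $\ell_\lambda$ is $G$-equivariant.

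\begin{prop}\label{leading}
If $f\in\A(X)_{\leq r}$ and $|\lambda|=r$, then $\ell_\lambda(f)\in I_{P_\lambda}(\T_\lambda)$. The common kernel on $\A(X)_{\leq r}$ of the maps $\ell_\lambda$ with $|\lambda|=r$ is $\A(X)_{<r}$.
\end{prop}
\begin{proof}
An exponent $e$ of $\ell_\lambda(f)(g)$ along $Q\cap M$ is an exponent of $f$ along $Q$, and
$$r^2=\la-e,\lambda\ra\leq\la p_Q(-e),\lambda\ra.$$
Since $|p_Q(-e)|\leq r$, this forces $p_Q(-e)=\lambda$, and Lemma \ref{cone} gives the first claim. It also shows that $\gamma(f)=r$ when $\ell_\lambda(f)\neq0$. Conversely, suppose that an exponent $e$ along $Q$ gives $\lambda=p_Q(-e)$ of norm $r$. Lemma \ref{cone} and the transitivity of constant terms show that $\ell_\lambda(f)\neq0$.
\end{proof}

\section{Growth under deformation}\label{deformation}

\subsection{Exponents of families}

\begin{df}
A map $s\mapsto f_s$ from $\C$ to $C^\infty(X)$ is \emph{holomorphic} if all $f_s$ are fixed by one compact open subgroup, and $\la f_s,\Phi\ra$ is entire for every $\Phi\in\Sc(X)$. It is a \emph{family} over a line $z_s$ if moreover $f_s\in\A(X)[z_s]$ for all $s$. The derivatives of a family at a point include its value there.
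\end{df}

By (\ref{lift}), constant terms preserve holomorphy and commute with derivatives.

\begin{LM}\label{occur}
Let $f_s$ be a family over $z_s$, and let $Q$ be split with Levi factor $L$. There is a set of lifts $y_s$ of $z_s$ to $\Omega(L)$, said to \emph{occur} in the family, with the following properties.
\begin{enumerate}
\item For generic $s$, the points at which some $(gf_s)_Q$ has a nonzero component are exactly the values $y_s$ of the occurring lifts. These components are meromorphic in $s$.
\item For each occurring lift there are $g\in G$ and a nonzero family $h_s$ on $X_Q$ over $y_s$ such that, for generic $s$, $h_s$ generates the same representation as the $y_s$-component of $(gf_s)_Q$.
\item Every derivative of the family at any $s_0$ lies in $\A(X)[z_{s_0}]$. Its exponents along $Q$ are among the $e(y_{s_0})$, with $y_s$ occurring.
\end{enumerate}
\end{LM}
\begin{proof}
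We begin with a remark. Let $h_s$ be holomorphic, and let $\zeta_s$ be a polynomial with entire coefficients in an element of the Bernstein centre. Suppose that, for uncountably many $s$, some power of $\zeta_s$ kills $h_s$. Then one power $\zeta_s^n$ does so for uncountably many $s$, hence for all $s$. By Leibniz's rule, $\zeta_{s_0}^{n(k+1)}$ kills the $k$-th derivative of $h_s$ at $s_0$.

Let $y^1_s,\dots,y^m_s$ be the distinct lifts. Choose $\zeta\in\fz(L)$ such that the entire functions $\zeta(y^i_s)$ are pairwise distinct. Let $K$ fix the family, let $g$ run over representatives of the finite set $Q\backslash G/K$, and put $h_s=(gf_s)_Q$. By the remark, $\prod_i(\zeta-\zeta(y_s^i))^n$ kills $h_s$ for some $n$. So the projection of $h_s$ on its $y^i_s$-component is given by a polynomial in $\zeta$ with meromorphic coefficients. Put
$$h_s^i=\prod_{j\neq i}(\zeta-\zeta(y^j_s))^nh_s.$$
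For generic $s$, this generates the same representation as the $y_s^i$-component of $h_s$. The remark, applied to $\zeta'-\zeta'(y^i_s)$ for all $\zeta'\in\fz(L)$, shows that it is a family over $y^i_s$. Either it vanishes identically, or it is nonzero for generic $s$. We say that $y_s^i$ occurs if the second alternative holds for some $g$. This proves 1 and 2.

For 3, apply the remark to $f_s$ and $\zeta'-\zeta'(z_s)$ for all $\zeta'\in\fz(G)$. Then apply it to $h_s$ and the product of the $\zeta'-\zeta'(y_s)$ over the occurring lifts, for all $\zeta'\in\fz(L)$.
\end{proof}

The next lemma says that a family can remain tempered modulo the centre only by moving in a central direction.

\begin{LM}\label{rigid}
Let $f_s$ be a nonzero family over $[L,\rho_{sb}]$, and $J\subset\R$ a nonempty open interval. Suppose that for generic $s$ with $\re s\in J$, every exponent $e$ of $f_s$ along every split $Q$ satisfies $\la e,u\ra\geq0$ for all $u\in\Lambda_Q$ orthogonal to $\fa_G$. Then $b\in\fa_G^-$.
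\end{LM}
\begin{proof}
Let $b'$ be the part of $b$ orthogonal to $\fa_G$. The function
$$q(t)=\la\re\rho+tb,b'\ra$$
is unchanged when $(L,\rho,b)$ is conjugated by $W$, so we may assume that $b$ is dominant. Let $P=P_b=MN$ and $y_s=[L,\rho_{sb}]\in\Omega(M)$, and let $V_s$ be generated by $f_s$.

For generic $s$, the subspace $(r_PV_s)[y_s]$ of $r_PC^\infty(X)$ is nonzero by Lemma \ref{jacquet}, and meets $\K_b$ trivially by Lemma \ref{kill}. Therefore $b\in\Lambda$, and $e(y_s)$ is an exponent of $f_s$ along $P$. As $\theta$ preserves $\fa_G$, we have $b'\in\Lambda_P$. The hypothesis gives $q\geq0$ on $J$.

The same argument for the family $f_{-s}$, whose direction is $-b$, gives $q\leq0$ on $J$. The slope of $q$ is $|b'|^2$, so $b'=0$. Thus $b\in\fa_G\cap\Lambda=\fa_G^-$.
\end{proof}

\subsection{The conservation law}

\begin{thm}\label{conservation}
Let $f_s$ be a nonzero family over a line $z_s$. There is a real number $c$, called the \emph{constant} of the family, such that
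$$\gamma(f_s)^2=\|z_s\|^2-c\quad\text{for generic }s.$$
For every $s_0$, each nonzero derivative $f$ of the family at $s_0$ satisfies $\gamma(f)^2\leq\|z_{s_0}\|^2-c$.
\end{thm}
\begin{proof}
For real $t$, let $\gamma(t)$ be the maximum of $|p_Q(-e(y_t))|$ over all split $Q$ and all lifts occurring along $Q$. This is a continuous function. By Lemma \ref{occur}, $\gamma(f_s)=\gamma(\re s)$ for generic $s$, and the derivatives at $s_0$ have growth at most $\gamma(\re s_0)$. So we must show that $\|z_t\|^2-\gamma(t)^2$ is constant.

The functions $|p_Q(-e(y_t))|^2$ are piecewise quadratic. So $\R$ is covered by the closures of finitely many open intervals $J$ on each of which one pair $(Q,y_s)$ attains the maximum and $\lambda(t)=p_Q(-e(y_t))$ is affine. By continuity it suffices to treat one such $J$. On it, $P_{\lambda(t)}$ is a fixed group $P=MN$ containing $Q$.

Let $y'_s=[L',\rho'_{sb'}]$ be the image of $y_s$ in $\Omega(M)$. It occurs along $P$, by transitivity of constant terms, and Lemma \ref{cone} gives $e(y'_t)^-=-\lambda(t)$ on $J$. Lemma \ref{occur} and Proposition \ref{leading} provide a nonzero family $h_s$ on $X_P$ over $y'_s$ such that $h_s\in\T_{\lambda(\re s)}$ for generic $s$ with $\re s\in J$. Lemma \ref{rigid}, applied to $X_P$, gives $b'\in\fa_M^-$.

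Thus the part of $\re\rho'+tb'$ orthogonal to $\fa_M^-$ does not depend on $t$, while its projection on $\fa_M^-$ is $-\lambda(t)$. Hence $\|z_t\|^2-|\lambda(t)|^2$ is constant on $J$.
\end{proof}

\section{The filtration theorem}\label{filtration}

We first construct a function with a prescribed leading term.

\begin{prop}\label{construct}
Let $\lambda\in\Lambda$ have norm $r>0$, and put $P=P_\lambda=MN$. Let $y\in\Omega(M)$ have image $z\in\Omega(G)$, and let $\varphi\in I_P(\T_\lambda[y])$ be nonzero. There is a family $f_s$, over a line with $z_0=z$, such that:
\begin{enumerate}
\item its constant is $\|z\|^2-r^2$, and $f_s$ is tempered when $\re s=1$;
\item some linear combination $f$ of its derivatives at $0$ lies in $\A(X)_{\leq r}$, has $\ell_\lambda(f)=\varphi$, and has $\ell_{\lambda'}(f)=0$ for all other $\lambda'\in\Lambda$ of norm $r$.
\end{enumerate}
\end{prop}
\begin{proof}
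The values of $\varphi$ generate a finite length subrepresentation $V$ of $\T_\lambda[y]$. Put $V_s=\beta_\lambda^sV\subset\A(X_P)$. Its infinitesimal character $y_s$ is a line with direction $\lambda$. Let $z_s$ be the image of $y_s$ in $\Omega(G)$. Since $e(y)^-=-\lambda$, for real $t$ we have
\begin{equation}\label{norm}
\|z_t\|^2=\|z\|^2-r^2+(1-t)^2r^2.
\end{equation}
Fix a maximal compact subgroup $K_0$ with $G=PK_0=\bar PK_0$. Restriction to $K_0$ defines flat sections of $I_P(V_s)$ and $I_{\bar P}(V_s)$. Let $\varphi_s$ be the flat section through $\varphi$, fixed by an open subgroup $K\subset K_0$.

\smallskip
\emph{Step 1: a holomorphic family of periods.} Take $\zeta$ as in Lemma \ref{kill} for the line $y_s$. Its transpose maps $r_{\bar P}\Sc(X)$ into the subrepresentation $\Sc(X_P)$ given by the open orbits. Dualising gives a map
$$\eta:C^\infty(X_P)\to r_PC^\infty(X)$$
whose composite with the projection to $C^\infty(X_P)$ is $\zeta$. Second adjointness gives
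$$\xi_s:I_{\bar P}(V_s)\to C^\infty(X),\qquad r_P(\xi_s)\circ\iota=\eta|_{V_s}.$$
Explicitly, $\la\xi_s\psi,\Phi\ra=\int_{K_0}\la\psi(k),{}^t\zeta\,\overline{k\Phi}\ra\,dk$, the bar denoting the image in $r_{\bar P}\Sc(X)$. So $\xi_s$ takes flat sections to families over $z_s$.

\smallskip
\emph{Step 2: normalisation.} By the geometric lemma of \cite{BZ}, the infinitesimal characters of $r_PI_{\bar P}(V_s)/\iota(V_s)$ lie on lines with directions $w\lambda\neq\lambda$. So for generic $s$, the $y_s$-component of $r_PI_{\bar P}(V_s)$ is $\iota(V_s)$. Let $(B_s\psi)(g)$ be the $y_s$-component of $(g\,\xi_s\psi)_P$. This defines a $G$-map
$$B_s:I_{\bar P}(V_s)\to I_P(V_s),$$
which is meromorphic in $s$ by Lemma \ref{occur}.

For generic $s$ it is injective. Otherwise, by Lemma \ref{jacquet}, $r_P(\ker B_s)$ would contain a nonzero vector $\iota(v)$, and we would have $\zeta v=0$, whereas $\zeta(y_s)\neq0$. The two induced representations have the same length, so $B_s$ is bijective for generic $s$. Its inverse on $K$-fixed vectors is meromorphic.

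Put $E_s=\xi_sB_s^{-1}\varphi_s$, and choose a nonzero entire function $d$ that clears the denominators of $B_s^{-1}\varphi_s$. Then $f_s=d(s)E_s$ is a family, and
\begin{equation}\label{ct}
(gE_s)_P=\varphi_s(g)+\psi_s(g),
\end{equation}
where the components of $\psi_s(g)$ lie on occurring lifts with directions different from $\lambda$. In particular $y_s$ occurs along $P$, and it is the only occurring lift with direction $\lambda$.

\smallskip
\emph{Step 3: the growth.} Let $\gamma(t)$ be as in the proof of Theorem \ref{conservation}. Consider a lift $y'_s$ occurring along a split $Q$, with direction $b'\in W\lambda$. As $t\to-\infty$,
$$|p_Q(-e(y'_t))|=|t|\,|p_Q(b')|+O(1).$$
If $b'\notin\Lambda_Q$, then $|p_Q(b')|<r$. If $b'\in\Lambda_Q$, then $b'=\lambda$, since both are dominant. In that case $Q\subset P$, and the image of $y'_s$ in $\Omega(M)$ occurs and has direction $\lambda$, so it is $y_s$. Thus, for generic $s$, $e(y'_s)$ is an exponent of an element of $V_s$. When $t=\re s<1$ we have $V_s\subset\T_{(1-t)\lambda}$, so $p_Q(-e(y'_t))=(1-t)\lambda$ by Lemma \ref{cone}.

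The second case does arise, for $(P,y_s)$. Hence $\gamma(t)=(1-t)r$ for $t\ll0$. By (\ref{norm}) and Theorem \ref{conservation}, the constant of the family is $\|z\|^2-r^2$, and
\begin{equation}\label{exact}
\gamma(t)=|1-t|\,r\quad\text{for all }t\in\R.
\end{equation}
This proves 1.

\smallskip
\emph{Step 4: the leading terms.} Let $f$ be the coefficient of $s^0$ in the Laurent expansion of $E_s$ at $0$. It is a linear combination of derivatives of $f_s$ at $0$, so $f\in\A(X)_{\leq r}$.

Let $\lambda'\in\Lambda$ have norm $r$. Suppose that a lift $y'_s$, occurring along $P_{\lambda'}$ with direction $b'\in W\lambda$, satisfies $e(y'_0)^-=-\lambda'$. By (\ref{exact}), for all $t<1$,
$$r^2-t\la b',\lambda'\ra=\la-e(y'_t),\lambda'\ra\leq\gamma(t)\,r=r^2-tr^2.$$
Taking $t$ of both signs gives $\la b',\lambda'\ra=r^2$, so $b'=\lambda'$. By dominance $\lambda'=\lambda$, and then $y'_s=y_s$.

By Lemma \ref{occur}, it follows that $\ell_{\lambda'}(f)=0$ for $\lambda'\neq\lambda$. The remark in the proof of that lemma, applied to $d(s)\psi_s(g)$, shows in the same way that no Laurent coefficient of $\psi_s(g)$ at $0$ has a component $y'$ with $e(y')^-=-\lambda$. So (\ref{ct}) gives $\ell_\lambda(f)=\varphi$.
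\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $X$ be a symmetric $G$-space, with arbitrary characters $\chi_x$.
\begin{enumerate}
\item For every $r\geq0$, the leading terms give an isomorphism of $G$-modules
$$\A(X)_{\leq r}/\A(X)_{<r}\ \xrightarrow{\ \sim\ }\bigoplus_{\lambda\in\Lambda,\ |\lambda|=r}I_{P_\lambda}\big(\T(X_{P_\lambda})_{-\lambda}\big).$$
The filtration has finitely many steps on each $\A(X)[z]$.
\item Every nonzero $f\in\A(X)[z]$ is the sum of an element of $\T(X)[z]$ and of finitely many derivatives at $0$ of families that are tempered on $\re s=1$ and have constant at least $\|z\|^2-\gamma(f)^2$.
\end{enumerate}
\end{thm}
\begin{proof}
The case $r=0$ of 1 is the definition of $\T(X)$. For $r>0$, the map is well defined and injective by Proposition \ref{leading}, and surjective by Proposition \ref{construct}. For 2, subtract from $f$ the functions that Proposition \ref{construct} attaches to the components of its leading terms. This lowers the growth, which takes finitely many values on $\A(X)[z]$, and we repeat.
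\end{proof}

\begin{rem}
The filtration does not split in general. Take the group case $X=PGL(2,F)$ and the infinitesimal character $z$ of the Steinberg representation. Then $\A(X)[z]$ is dual to a completion of the Hecke algebra with local centre, so it is indecomposable. Its tempered part is spanned by the coefficients of the Steinberg representation.
\end{rem}

\section{Comparison with the Plancherel decomposition}\label{plancherel}

In this section $X=\mathbf X(F)$ and all $\chi_x$ are trivial, so that $\Sc(X)=C_c^\infty(X)$.

\subsection{Reminder on the Schwartz space}

Let $Q$ be split with Levi factor $L$, and $\tau$ an irreducible unitary representation of $L$. Let $\A_2(\tau)$ be the $\tau$-isotypic space of functions on $X_Q$ that are square-integrable modulo the centre. We call $(Q,\tau)$ a \emph{discrete pair} if $\A_2(\tau)\neq0$. Twisting by $i\fa_L^-$ partitions the discrete pairs into compact orbits $D$, with complexifications $D_\C$. The number $\|z\|^2$, where $z$ is the infinitesimal character of $I_Q(\tau)$, depends only on $D$. We denote it by $c(\tau)$ or $c(D)$.

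Let $\mathcal C(X)$ be the Harish-Chandra Schwartz space. We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item \emph{(\cite{AAG,D1,SV,DHS})} For each compact open $K$, the $\fz(G)$-module $\Sc(X)^K$ is finitely generated, and only finitely many $D$ have $I_Q(\tau)^K\neq0$.
\item \emph{(\cite{DH,DHS}; see Remark \ref{asymptotic})} An admissible function is tempered if and only if it extends to a continuous linear form on $\mathcal C(X)$.
\item \emph{(\cite[Introduction]{DHS})} On each $D_\C$ there is an algebraic vector bundle $\mathcal L_D$, of finite rank on $K$-fixed vectors, whose fibre at $\tau_\nu$ is the contragredient of $I_Q(\A_2(\tau)_\nu)$. There are $G$-maps $\Phi\mapsto\hat\Phi_D$ from $\Sc(X)$ to the rational sections of $\mathcal L_D$ with no pole on $D$. They realise the Plancherel decomposition $L^2(X)$, and extend to a topological isomorphism from $\mathcal C(X)$ onto the smooth sections over $\coprod D$ that are invariant under the scattering operators. These operators are regular on $\coprod D$, and lift the action on discrete pairs of the finite Weyl groupoid of $X$.
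\end{enumerate}
\end{thm}

By 2 and 3, the elements of $\T(X)[z]$ are the distributions on $\coprod D$ supported at the finitely many points above $z$, modulo the scattering operators. The distributions supported at $(Q,\tau)$ form the representation $I_Q(\A_2(\tau)\otimes\Sym\fa_{L,\C}^-)$. Here $\Sym\fa^-_{L,\C}$ is the $L$-module of polynomials in the functions $\log m^\nu$, $\nu\in\fa_L^-$.

Apply this to $X_{P_\lambda}$, twist by $-\lambda$, and induce. For a discrete pair with $Q\subset P_\lambda$, let $W_{\tau,\lambda}$ be its stabiliser in the Weyl groupoid of $X_{P_\lambda}$, and put
$$\mathcal E(Q,\tau,\lambda)=I_Q\big(\A_2(\tau)_{-\lambda}\otimes\Sym\fa^-_{L,\C}\big)^{W_{\tau,\lambda}}.$$
The finite group acts through the scattering operators of $X_{P_\lambda}$ at the unitary point $\tau$. We obtain
\begin{equation}\label{discrete}
I_{P_\lambda}(\T_\lambda)\simeq\bigoplus_{(Q,\tau)}\mathcal E(Q,\tau,\lambda).
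\end{equation}
Here and below, $(Q,\tau)$ runs over the discrete pairs with $Q\subset P_\lambda$, modulo that groupoid. The infinitesimal character $z$ of $\mathcal E(Q,\tau,\lambda)$ satisfies $\|z\|^2=c(\tau)+|\lambda|^2$.

\subsection{The filtration of compactly supported functions}

Let $\Sc_{<c}$ be the space of $\Phi\in\Sc(X)$ such that $\hat\Phi_D=0$ whenever $c(D)\geq c$. It is the intersection of $\Sc(X)$ with the sum of the series of $L^2(X)$ that have $c(D)<c$. Define $\Sc_{\leq c}$ in the same way. On $K$-fixed vectors this filtration is finite.

For a representation $\Pi$, let $\Pi^\dagger$ be the space of $\fz(G)$-finite vectors in $\Pi^\vee$, so that $\Sc(X)^\dagger=\A(X)$. By the Artin--Rees lemma, $\Pi\mapsto\Pi^\dagger$ is exact on representations whose spaces $\Pi^K$ are finitely generated over $\fz(G)$. For those, $\Pi^\dagger[z]$ is the continuous dual of the completion of $\Pi$ at the contragredient of $z$.

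\begin{thm}\label{algebraic}
A nonzero $f\in\A(X)[z]$ vanishes on $\Sc_{<c}$ if and only if $\gamma(f)^2\leq\|z\|^2-c$. Consequently
$$(\Sc_{\leq c}/\Sc_{<c})^\dagger\ \simeq\ \bigoplus_{\lambda\in\Lambda}\ \bigoplus_{(Q,\tau):\ c(\tau)=c}\mathcal E(Q,\tau,\lambda).$$
\end{thm}
\begin{proof}
Suppose that $\gamma(f)^2\leq\|z\|^2-c$. A tempered function with infinitesimal character $z'$ factors through the $\hat\Phi_D$ with $c(D)=\|z'\|^2$. So it vanishes on $\Sc_{<c}$ if $\|z'\|^2\geq c$. This applies to the tempered term in part 2 of Theorem \ref{main}. Each family $f_s$ appearing there is tempered on $\re s=1$, where $\|z_s\|^2$ equals its constant, which is at least $c$. So for $\Phi\in\Sc_{<c}$, the entire function $\la f_s,\Phi\ra$ vanishes on that line, hence everywhere. Therefore $\la f,\Phi\ra=0$.

Conversely, let $f$ be $K$-fixed and vanish on $\Sc_{<c}$. By finite generation, the $\hat\Phi_D$ with $\Phi\in\Sc(X)^K$ have a common denominator $d_D$. The maps $\Phi\mapsto d_D\hat\Phi_D$ embed $(\Sc(X)/\Sc_{<c})^K$ in the module of regular sections of $\mathcal L_D^K$ over finitely many $D_\C$ with $c(D)\geq c$. This module is finitely generated over $\fz(G)$, so by Artin--Rees $f$ extends to a $\fz(G)$-finite linear form on it. Thus $f$ is a finite sum of partial derivatives, at points above $z$, of holomorphic maps $\nu\mapsto f_\nu$ on spaces $\fa^-_{L,\C}$, given on $\Sc(X)^K$ by
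$$\la f_\nu,\Phi\ra=\la v(\tau_\nu),(d_D\hat\Phi_D)(\tau_\nu)\ra.$$
Here $v$ is a regular section of the dual bundle. Let $z_\nu$ be the infinitesimal character of $I_Q(\tau_\nu)$.

For imaginary $\nu$, the function $f_\nu$ is tempered and $\|z_\nu\|^2=c(D)$. Every point $\nu=\nu_1+i\nu_2$ lies on the line $s\mapsto s\nu_1+i\nu_2$. If the family along this line is nonzero, its constant is therefore $c(D)$. So Theorem \ref{conservation} gives
$$\gamma(f_\nu)^2\leq\|z_\nu\|^2-c(D)\quad\text{whenever }f_\nu\neq0.$$
It follows that along any line with real direction, the family is zero or has constant at least $c(D)$. By Theorem \ref{conservation} again, the same bound holds for all iterated derivatives along such lines. These span all partial derivatives, which proves the first assertion.

The first assertion identifies the $z$-component of $(\Sc_{\leq c}/\Sc_{<c})^\dagger$ with that of $\A(X)_{\leq r}/\A(X)_{<r}$, where $r^2=\|z\|^2-c$; it is zero if $\|z\|^2<c$. The second assertion now follows from Theorem \ref{main} and (\ref{discrete}).
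\end{proof}

Write $\EP=\sum_i(-1)^i\dim\Ext^i$.

\begin{cor}
For every representation $\pi$ of $G$ of finite length,
$$\sum_{x\in X/G}\EP_{G_x}(\pi,\C)=\sum_{\lambda\in\Lambda}\ \sum_{(Q,\tau)}\EP_G\big(\pi,\mathcal E(Q,\tau,\lambda)\big),$$
and only finitely many terms are nonzero.
\end{cor}
\begin{proof}
We may work in one Bernstein block, which is noetherian and of finite homological dimension. Let $\Pi$ be finitely generated, with a finite resolution by finitely generated projectives $\Pi_j$. Each $\Pi_j^\vee$ is injective. So is $\Pi_j^\dagger$, because $\Hom_G(-,\Pi_j^\dagger)$ is exact on finitely generated modules, by Artin--Rees. Since $\Hom_G(\pi,\Pi_j^\dagger)=\Hom_G(\pi,\Pi_j^\vee)$, we get $\Ext^i_G(\pi,\Pi^\vee)=\Ext^i_G(\pi,\Pi^\dagger)$, and the total dimension is finite. By Shapiro's lemma, the left side of the formula is $\EP_G(\pi,\Sc(X)^\vee)$. Now apply additivity to the filtration of Theorem \ref{algebraic}.
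\end{proof}

\section{Distinguished standard modules in terms of discrete series}\label{standard}

We allow arbitrary characters again, and relate the filtration to the classification in \cite{M}. Let $x\in X$ satisfy $\theta_x(A_0)=A_0$, and let $\mathfrak h$ and $\mathfrak q$ be the $+1$ and $-1$ eigenspaces of $\theta_x$ on $\mathrm{Lie}(G)$. A $\theta_x$-fixed $\mu\in\fa$ acts on the root space of $\alpha$ by $\la\alpha,\mu\ra$. Let $\rho_{\mathfrak h}(\mu)$ and $\rho_{\mathfrak q}(\mu)$ be the sums of its positive weights on $\mathfrak h$ and $\mathfrak q$. Let $\re\chi_x\in\fa$ be the $\theta_x$-fixed vector giving $|\chi_x|$ on $A_0\cap G_x$. We call $X$ a \emph{tempered space} if, for all such $x$ and $\mu$,
\begin{equation}\label{tempered}
\rho_{\mathfrak h}(\mu)+2\la\re\chi_x,\mu\ra\leq\rho_{\mathfrak q}(\mu).
\end{equation}
For unitary characters this is the condition of Benoist and Kobayashi \cite{BK}. It passes to $X_P$, since $\mathrm{Lie}(N)\oplus\mathrm{Lie}(\bar N)$ contributes equally to both sides. The following lemma replaces the case analysis of \cite[\S3]{M}.

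\begin{LM}\label{positivity}
Let $X$ be a tempered space, and keep the notation of Proposition \ref{geometric}. Let $\sigma$ be an irreducible tempered representation of $M$, and let $\lambda\in\fa_M$ be nonnegative on the roots in $U$. If $\Hom_M(\sigma_\lambda,D_x)\neq0$, then $\theta_x\lambda=-\lambda$. If moreover $\sigma$ is square-integrable, then $\theta_x(M)=M$.
\end{LM}
\begin{proof}
By Frobenius reciprocity, $r_Q\sigma$ has a central exponent with real part $e\in\fa_L$ such that
$$\la e+\lambda,\mu\ra=\la\re\delta_x+\re\chi_x,\mu\ra$$
for all $\theta_x$-fixed $\mu\in\fa_L$. Take $\mu=\nu+\theta_x\nu$, where $\nu\in\fa_M$ is nonnegative on the roots in $U$.

Let $\mathfrak u'$ be the Lie algebra of the unipotent radical of $R\cap\theta_x(R)$, and $\mathfrak w$ that of $U\cap\theta_x(\bar U)$. The unipotent radical of $QU$ has Lie algebra $\mathfrak u'\oplus\mathfrak w$. The roots of $\mathfrak w$ are permuted by $-\theta_x$, so $\mu$ has trace zero on $\mathfrak w$. Also $\mu$ is nonnegative on $\mathfrak u'$, and $\mathfrak w\oplus\theta_x\mathfrak w$ contributes equally to $\rho_{\mathfrak h}$ and $\rho_{\mathfrak q}$. Hence
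$$\la\re\delta_x,\mu\ra=\mathrm{tr}(\mu|\mathfrak u'\cap\mathfrak h)-\tfrac12\mathrm{tr}(\mu|\mathfrak u')=\tfrac12\big(\rho_{\mathfrak h}(\mu)-\rho_{\mathfrak q}(\mu)\big),$$
and (\ref{tempered}) gives $\la e+\lambda,\mu\ra\leq0$.

A root $\alpha$ in the unipotent radical of $Q$ has $\la\alpha,\mu\ra=\la\theta_x\alpha,\nu\ra\geq0$, because $\theta_x\alpha$ is a root in $U$. So $\la e,\mu\ra\geq0$ by Casselman's criterion. For $\nu=\lambda$ we have $\la\lambda,\mu\ra=|\mu|^2/2$, so $\mu=0$, which is the first claim.

Now take $\nu$ strictly positive on the roots in $U$. Then $\la\lambda,\mu\ra=0$. If $\sigma$ is square-integrable and $Q\neq M$, then $\la e,\mu\ra>0$, a contradiction. So $Q=M$, which means $\theta_x(M)=M$.
\end{proof}

\begin{thm}\label{classification}
Let $X$ be a tempered space.
\begin{enumerate}
\item For each split $P$, all irreducible subquotients of $\T(X_P)$ are tempered. So the graded pieces in Theorem \ref{main} are unions of successive extensions of contragredients of standard modules of $G$.
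\item Let $R=MU$, let $\sigma$ be an irreducible square-integrable representation of $M$, and let $\lambda\in\fa_M$ be nonnegative on the roots in $U$. Then $I_R(\sigma_\lambda)$ is distinguished if and only if there is $x\in X$ with $\theta_x(M)=M$ and $\Hom_{M_x}(\sigma_\lambda,\delta_x\chi_x)\neq0$.
\end{enumerate}
\end{thm}
\begin{proof}
For 1 we may take $P=G$. Suppose that a finite length $V\subset\T(X)$ has a nontempered subquotient. Among the real exponents $e$ of the standard Jacquet modules of $V$, choose one for which the dominant vector $\lambda$ nearest to $-e$ has the largest norm. Then $\lambda\neq0$. As in Proposition \ref{leading}, the part of $r_{P_\lambda}V$ with real central exponent $-\lambda$ is nonzero and tempered up to twist. So it contains some $\sigma_{-\lambda}$ with $\sigma$ irreducible and tempered. By Lemma \ref{positivity} for $R=\bar P_\lambda$, this subrepresentation does not lie in $\K_\lambda$. Hence $\lambda\in\Lambda$ and $-\lambda$ is an exponent of an element of $V$, which contradicts $V\subset\T(X)$.

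In 2, we have $\Hom_G(I_R\sigma_\lambda,C^\infty(X))=\Hom_M(\sigma_\lambda,(r_R\Sc(X))^\vee)$. So the condition is necessary by Proposition \ref{geometric} and Lemma \ref{positivity}. It is known to be sufficient, for every finite length inducing representation and every symmetric space: see \cite{MOY1} for trivial characters and \cite{CM} in general.
\end{proof}

\begin{rem}
Take $G=GL(2m,F)$, $H=GL(m,F)\times GL(m,F)$ and $\chi(g_1,g_2)=\alpha(\det g_1/\det g_2)$. For $\mu=(a_i;b_j)$, let $n(t)=\#\{i:a_i>t\}-\#\{j:b_j>t\}$. Then
$$\rho_{\mathfrak q}(\mu)-\rho_{\mathfrak h}(\mu)=\int_\R n(t)^2dt\geq\Big|\sum a_i-\sum b_j\Big|,$$
with equality when $\mu$ has a single nonzero coordinate. So (\ref{tempered}) holds exactly when $|\re\alpha|\leq1/2$, the range considered in \cite{M}. Theorem \ref{main} applies to all $\alpha$ and to all maximal Levi subgroups.
\end{rem}

\begin{rem}
Take the characters trivial. By Prasad's theorem \cite{P}, an irreducible generic representation can be distinguished only if $\theta$ takes some Borel subgroup over $\bar F$ to an opposite one. In that case $\rho_{\mathfrak h}\leq\rho_{\mathfrak q}$ by \cite[Example 1.3 and (1.1)]{BK}. So for every symmetric pair, Theorem \ref{classification} reduces to discrete series the distinction of the irreducible generic representations that are induced from essentially square-integrable ones.
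\end{rem}

\end{document}
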